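\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\QExc}{\mathsf{QExc}}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bfP}{\mathbf P}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fork}{fork}
\DeclareMathOperator{\fuse}{fuse}
\DeclareMathOperator{\cu}{cup}
\DeclareMathOperator{\ca}{cap}

\begin{document}
\title{Sufficiency of the quantum exceptional relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

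\begin{abstract}
Morrison, Snyder and Thurston showed that a trivalent ribbon category whose $4$-box space has dimension at most $5$ satisfies a two-parameter system of skein relations, away from a few roots of unity. They conjectured that these relations evaluate every knotted trivalent graph. We prove this over any base ring and at all parameter values allowed by their conjecture. Consequently the two parameters determine the category up to negligible morphisms. We also prove that every box space is finitely generated, provided that $v^{12}+1$ is invertible. As applications we obtain the conjectured exceptional analogues of level-rank duality for semisimplified diagram categories, and a braid-reversing autoequivalence of $F_4$ at level $4$.
\end{abstract}

\maketitle

\section{Introduction}

The HOMFLY-PT and Kauffman relations evaluate every link, because they let one change a crossing at the cost of simpler links. The relations proposed by Morrison, Snyder and Thurston \cite{MST} for the exceptional Lie algebras also let one change a crossing. But this creates trivalent vertices, and after the last crossing is removed one is left with a planar graph that need not have any reducible face. In \cite{MST} the exceptional invariants are computed for links of Conway width at most $6$, and it is conjectured that the relations always suffice. In this paper we prove that they do, by induction on bridge number.

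\subsection{The quantum exceptional relations}

We work with linear combinations of framed unoriented trivalent tangles, read from bottom to top. They are generated by
\[
\cu\colon 0\to2,\qquad \ca\colon 2\to0,\qquad \fork\colon 1\to2,\qquad \fuse\colon 2\to1,
\]
and $\beta^{\pm1}\colon2\to2$, where $\beta$ is the negative crossing. A subscript $i$ means that the morphism is placed with $i-1$ vertical strands to its left. Put
\[
e=\cu\ca,\qquad I=\fork\fuse,\qquad H=\fuse_1\fork_2\qquad\text{in }\End(2).
\]

Let $R$ be a commutative $\mathbb Q$-algebra containing units $v,w$. Following \cite{MST}, set
\begin{gather*}
\Psi_1=v-v^{-1},\quad \Psi_2=v+v^{-1},\quad \Psi_3=v^2+1+v^{-2},\quad \Psi_6=v^2-1+v^{-2},\\
[\lambda]=w-w^{-1},\qquad [\lambda-1]=wv^{-1}-w^{-1}v .
\end{gather*}
\emph{We assume throughout that the elements of}
\[
\bfP=\{v,w,\Psi_1,\Psi_2,\Psi_3,\Psi_6,[\lambda],[\lambda-1]\}
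\]
\emph{are invertible.} Write $u=v^6$, $c=\Psi_6/\Psi_1$ and $\mu=[\lambda][\lambda-1]$. Then $u$, $c$, $\mu$, $u^2-1$ and $v^4-1$ are units.

The ribbon category $\QExc_{R,v,w}$ of \cite[Definition 1.12]{MST} is defined by the relations
\begin{gather}
\begin{gathered}
\ca\cu=d,\qquad \fuse\cu=0,\qquad \fuse\fork=b,\qquad H\fork=t\fork,\\
\beta\fork=-u\fork,\qquad \beta\cu=u^2\cu,
\end{gathered}\label{eq:simple}\\
v^{-3}\beta H+vI-v^{-1}H=\frac{\mu}{\Psi_1}\bigl(\beta+v^4e+v^{-4}\bigr),\label{eq:jac}\\
H=I+c(\beta-\beta^{-1})+\mu(1-e),\label{eq:cross}
\end{gather}
together with a relation for the square $H^2$. Here $d,b,t$ are explicit elements of $R$. We will need neither their values nor the square relation. Equations \eqref{eq:jac} and \eqref{eq:cross} are the quantum exceptional Jacobi and crossing relations.

\subsection{Sufficiency}

Let $F_n=\Hom(0,n)$ be the $n$-box space of $\QExc_{R,v,w}$, and let $\tau=\fork_1\cu\in F_3$ be the trivalent vertex. The quantum sufficiency conjecture \cite[Conjecture 1.14]{MST} has two parts. It gives spanning sets for $F_0,\dots,F_4$, and it asserts that every $F_n$ is finitely generated. We prove the first part as stated.

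\begin{theorem}\label{thm:suff}
The module $F_0$ is spanned by the empty diagram, $F_1=0$, $F_2$ is spanned by the strand, $F_3$ is spanned by $\tau$, and $F_4\cong\End(2)$ is spanned by $1,e,I,H,\beta$.
\end{theorem}

We prove the second part after inverting one more polynomial.

\begin{theorem}\label{thm:fg}
If $v^{12}+1$ is invertible, then every $F_n$ is a finitely generated $R$-module. It is spanned by braids applied to tensor products of cups and copies of $\tau$.
\end{theorem}

This leaves one piece of the conjecture open, namely finite generation for $n\ge6$ when $v^{12}+1$ is not invertible. Over $\CC$ that means that $v$ is a primitive $8$th or $24$th root of unity. Theorem~\ref{thm:suff} does cover these values. We neither use nor address the consistency conjecture of \cite{MST}, which concerns the annihilator of the empty diagram.

\subsection{Recognition theorems}

A \emph{trivalent ribbon category} over $\CC$ is a ribbon category generated by a trivalent vertex, with box spaces of dimensions $1,0,1,1$ for $n=0,1,2,3$, and with non-zero circle and bigon. We take its objects to be the tensor powers of the strand.

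The main result of \cite{MST} (Theorems 1 and 2 and Corollary 1.20 there) is the following. If $\cC$ is such a category and $\dim\cC(4)\le5$, then $\cC$ satisfies a Jacobi relation with some parameter $v$. If $v^{10}\ne1$ and $v^{12}\neq1$, then also $v^8\ne1$, and there is a full ribbon functor
\begin{equation}\label{eq:functor}
\QExc_{\CC,v,w}\longrightarrow\cC
\end{equation}
for some $w$. This does not say how many categories have given parameters. We show that there is essentially at most one. Recall that a morphism $f$ is \emph{negligible} if $\operatorname{tr}(fg)=0$ for all $g$.

\begin{theorem}\label{thm:rec}
In this situation, \eqref{eq:functor} becomes an isomorphism after both sides are divided by negligible morphisms. So $(v,w)$ determines $\cC$ up to negligible morphisms. All $\Hom$ spaces of $\cC$ are finite dimensional, except possibly when $v$ is a primitive $24$th root of unity.

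Conversely, if $\QExc_{\CC,v,w}\neq0$ and $bd\ne0$, then $\QExc_{\CC,v,w}$ is a trivalent ribbon category whose $4$-box space has dimension at most $5$.
\end{theorem}

The known quantum groups give curves in the $(v,w)$-plane. Their intersections are tabulated in \cite[\S6.8]{MST}, where it is observed that sufficiency would give an equivalence of semisimplified diagram categories at each of $49$ points. These equivalences now hold unconditionally (Corollary~\ref{cor:int}). The next theorem passes from diagram categories to modular categories. It does not assume that the functors are full.

\begin{theorem}\label{thm:mod}
For $i=1,2$, let $\cC_i$ be a Galois conjugate of a unitary modular category, tensor generated by a simple object $X_i$ with $\dim\Hom(X_i\otimes X_i,X_i)=1$. Suppose that, for the same $(v,w)$, there are ribbon functors $\QExc_{\CC,v,w}\to\cC_i$ sending the strand to $X_i$. Then there is a ribbon equivalence $\cC_1\simeq\cC_2$ sending $X_1$ to $X_2$.
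\end{theorem}

In particular, $F_4$ at level $4$ is equivalent to its reverse (Corollary~\ref{cor:F4}). This was predicted in \cite[\S6.8]{MST}, in connection with a question of Edie-Michell about the Extended Haagerup subfactor.

\subsection{Outline of the proof}

We put a diagram in bridge position and try to remove a cap or a vertex from the top. That cap or vertex is described by an arc in a punctured disc. A relation among $5$-boxes lets us shorten the arc by surgery, but only after multiplying by $\sigma+1$ for a half twist $\sigma$. The half twists that occur generate the braid group, so the only obstruction is a vector on which all half twists act by $-1$. Comparing full twists shows that such a vector is killed by $v^{24}-1$, and by $v^{12}-1$ if the number of boundary points is odd.

\subsection{Other work}

Kuperberg \cite{Kup} evaluated closed $G_2$ webs by an Euler characteristic argument, and Morrison, Peters and Snyder \cite{MPS} used the same principle to classify small trivalent categories. It needs every pentagon to reduce to smaller planar diagrams, which fails here. Snyder and Spencer \cite{SS} have recently proved recognition theorems over rings for $G_2$ and for Deligne's $S_t$, and they point out the lack of corresponding skein theories in types $E$ and $F$.

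The proof of Theorem~\ref{thm:fg} goes through a cubic quotient $Q_n$ of the braid algebra. It was introduced by Marin \cite{Mar2}, who attributes its defining relation to Ishii. Marin proved finite generation of $Q_n$ for $n\le5$. We need it for all $n$, so we include a proof. Westbury \cite{Wes} uses the same algebras to study the exceptional series up to the fifth tensor power.

Surgery on arcs is a standard tool in surface topology; see Hatcher \cite{Hat}. The last step in the proof of Theorem~\ref{thm:mod} is the uniqueness of modularization, due to Brugui\`eres \cite{Bru} and M\"uger \cite{Mug}.

\section{Background}

\begin{definition}
Let $G_n\subset F_n$ be the span of the diagrams $gD$, where $g$ lies in the braid group $B_n$ and $D$ is a tensor product of cups and copies of $\tau$.
\end{definition}

Thus $G_1=0$, and $G_0$, $G_2$, $G_3$ are spanned by the empty diagram, the cup, and $\tau$.

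\subsection{Four boundary points}

Substituting \eqref{eq:cross} into \eqref{eq:jac} and using \eqref{eq:simple} gives, for some $\kappa\in R$,
\begin{equation}\label{eq:I}
I=p(\beta)+\kappa e,\qquad p(x)=\frac{(x+1)(x-w^2)(x-v^2w^{-2})}{v^4\Psi_1\,x}.
\end{equation}
Let $\cA$ be the subalgebra $R[\beta^{\pm1}]+Re$ of $\End(2)$. Each element of $\cA$ acts by a scalar on each of $\cu$, $\ca$, $\fork$ and $\fuse$.

\begin{lemma}\label{lem:four}
The algebra $\cA$ is spanned by $1,e,I,\beta,\beta^{-1}$, and also by $1,e,I,H,\beta$. It is invariant under rotation, and it corresponds to $G_4$ under $\End(2)\cong F_4$.
\end{lemma}

\begin{proof}
The extreme coefficients of $p$ are units. So \eqref{eq:I} and its product with $\beta^{-1}$ show that the span of the first list contains $\beta^{\pm2}$. This span is therefore stable under $\beta^{\pm1}$, and equals $\cA$. By \eqref{eq:cross} the second list has the same span.

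Rotation exchanges $1$ with $e$, $I$ with $H$, and $\beta$ with $\beta^{-1}$, so it preserves $\cA$. Hence $\cA$ is stable under attaching a crossing at any two adjacent points, which gives $G_4\subset\cA$. Conversely, $e$ and the powers of $\beta$ are braids applied to two cups.
\end{proof}

Cups and forks slide down through braids, and $\fork_i\tau\in G_4$ by the lemma. Therefore
\begin{equation}\label{eq:up}
\cu_iG_n\subset G_{n+2},\qquad \fork_iG_n\subset G_{n+1}.
\end{equation}

\subsection{Five boundary points}

In $\Hom(3,2)$ put $A=\fuse_1\beta_2$ and $B=\fuse_1\beta_2^{-1}$. The following identities are isotopies.
\begin{equation}\label{eq:iso}
\begin{aligned}
\fuse_2\beta_1&=\beta B, & \fuse_1I_2&=H\fuse_2, & \fuse_1e_2&=\fork\ca_2,\\
\fuse_2\beta_1^{-1}&=\beta^{-1}A, & \fuse_2I_1&=H\fuse_1, & \fuse_2e_1&=\fork\ca_1,\\
\fuse_1H_2&=\fuse_2H_1, & e\fuse_1&=e\fuse_2 .
\end{aligned}
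\end{equation}

\begin{lemma}\label{lem:five}
The module $G_5$ lies in a finitely generated submodule $U\subset F_5$ with $\fuse_kU\subset G_4$ for all $k$.
\end{lemma}

\begin{proof}
Draw diagrams in a disc, with the boundary points numbered modulo $5$. Let $L$ be the span of all $\fork_j(\cA)$ and $\cu_j\tau$. Let $T_j$ be the span of the triangles whose three corners are a trivalent vertex carrying the point $j$, a box from $\cA$ carrying $j+1,j+2$, and a box from $\cA$ carrying $j+3,j+4$.

Viewed in $\Hom(3,2)$, we have $T_1=\cA\fuse_1\cA_2$ and $T_3=\cA\fuse_2\cA_1$. By Lemma~\ref{lem:four} and \eqref{eq:iso},
\[
T_1+L=\cA A+\cA B+L=T_3+L.
\]
Rotating this equality shows that $U=T_j+L$ is independent of $j$.

The crossings $\beta_k^{\pm1}$ preserve $T_{k-1}$, and they send each generator of $L$ into $L$ or into some $T_j$. So $U$ is stable under braids, and hence contains $G_5$.

Applying $\fuse_k$ to a triangle in $T_{k-1}$ turns one box into a multiple of a vertex, and leaves $H$ composed with the other box. Applying it to a generator of $L$ also gives an element of $\cA$.
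\end{proof}

The next lemma contains the two relations on which the induction rests.

\begin{lemma}\label{lem:key}
Put $f(x)=p(x)+c(x-x^{-1})$. Then
\begin{align}
c(\beta+1)(\beta^{-1}A-B)&=f(\beta)(\fuse_1-\fuse_2)+\mu\fork(\ca_2-\ca_1),\label{eq:key}\\
c(\ca_1\beta_2-\ca_1\beta_2^{-1})&=\fuse(\fuse_1-\fuse_2)+\mu(\ca_2-\ca_1).\label{eq:keycap}
\end{align}
\end{lemma}

\begin{proof}
Expand both sides of $\fuse_1H_2=\fuse_2H_1$ using \eqref{eq:cross} and \eqref{eq:iso}:
\begin{multline*}
H\fuse_2+c(A-B)+\mu(\fuse_1-\fork\ca_2)\\
=H\fuse_1+c(\beta B-\beta^{-1}A)+\mu(\fuse_2-\fork\ca_1).
\end{multline*}
Now $H-\mu=f(\beta)+(\kappa-\mu)e$, and $e$ kills $\fuse_1-\fuse_2$. This gives \eqref{eq:key}.

For \eqref{eq:keycap}, expand $\ca_1H_2$ using \eqref{eq:cross}. Then use the isotopies $\ca_1H_2=\fuse\fuse_1$, $\ca_1I_2=\fuse\fuse_2$ and $\ca_1e_2=\ca_2$.
\end{proof}

\section{Main results}

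\subsection{Sign vectors}

Let $\fa$ be the kernel of the homomorphism $R[B_m]\to R$ sending each $\beta_i$ to $-1$. A \emph{half twist} is a conjugate of $\beta_1$. If the half twists $\sigma_j$ generate $B_m$, then the elements $\sigma_j+1$ generate $\fa$, both as a left ideal and as a right ideal. For $m\ge3$ define the $B_m$-submodule
\[
S_m=\{z\in F_m : \fa^kz\subset G_m\text{ for some }k\}.
\]

\begin{lemma}\label{lem:S}
Let $m\ge3$.
\begin{enumerate}
\item If half twists $\sigma_1,\dots,\sigma_r$ generate $B_m$ and each $(\sigma_j+1)z$ lies in $S_m$, then $z\in S_m$.
\item If $m$ is odd, or if $u^2+1$ is invertible, then $S_m=G_m$.
\item $\fuse_iS_m=\fuse_iG_m$.
\item All the $\beta_i$ induce the same operator on $S_m/G_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This holds because $\fa^{k+1}z=\sum_j\fa^k(\sigma_j+1)z$.

(2) By induction on $k$ it is enough to treat $z$ with $\fa z\subset G_m$. The ribbon twist is $u^2$ on one strand and is natural. Viewing $z$ in $\Hom(0,m)$ and in $\Hom(1,m-1)$ gives
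\[
(\beta_1\cdots\beta_{m-1})^mz=u^{2m}z,\qquad (\beta_1\cdots\beta_{m-2})^{m-1}z=u^{2m-4}z .
\]
Both braids have even length, so they fix $z$ modulo $G_m$. Hence $(u^4-1)z\in G_m$, and $(u^2-1)z\in G_m$ if $m$ is odd. Under either hypothesis we have multiplied $z$ by a unit.

(3) We have $\fuse_i(\beta_i+1)^kz=(1-u)^k\fuse_iz$, and $1-u$ is a unit.

(4) Put $a_i=\beta_i+1$. The braid relation reads
\[
a_i-a_{i+1}=(a_i^2-a_{i+1}^2)-(a_ia_{i+1}a_i-a_{i+1}a_ia_{i+1}).
\]
So the two-sided ideal $\fc$ generated by the $\beta_i-\beta_{i+1}$ satisfies $\fc\subset\fa\fc+\fc\fa$. Thus $\fc\subset\fa^k$ for all $k$.
\end{proof}

\begin{definition}
If $m$ is odd or $m\le4$, put $N_m=G_m$. If $m\geq6$ is even, put
\[
N_m=\{z\in S_m:\fork_1z\in G_{m+1}\}.
\]
\end{definition}

If $u^2+1$ is invertible then $N_m=G_m$ for all $m$, and a reader interested only in that case can skip the next lemma.

\begin{lemma}\label{lem:N}
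Each $N_m$ is a $B_m$-submodule containing $G_m$, and
\[
\fork_iN_m\subset G_{m+1},\qquad \cu_iN_m\subset N_{m+2},\qquad \fuse_iN_m=\fuse_iG_m .
\]
If $m\ge6$ is even, $z\in S_m$, and $\fork_iz\in G_{m+1}$ for some $i$, then $z\in N_m$.
\end{lemma}

\begin{proof}
By \eqref{eq:up} we have $G_m\subset N_m$, and we may assume that $m\ge6$ is even. Let $z\in N_m$ and $g\in B_m$. By Lemma~\ref{lem:S}(4), $gz\equiv\beta_3^kz$ modulo $G_m$ for some $k$. Since $\fork_1\beta_3^kz=\beta_4^k\fork_1z$, we get $gz\in N_m$. We can write $\fork_i=g'\fork_1g$ for braids $g,g'$, and both assertions about forks follow. The assertion about $\fuse_i$ follows from Lemma~\ref{lem:S}(3).

Put $z_i=\cu_iz$. These elements differ by braids, so it remains to prove $z_1\in N_{m+2}$. As $\fork_3z_1=\cu\otimes\fork_1z\in G_{m+3}$, we only need $z_1\in S_{m+2}$. We induct on the least $k$ with $\fa^kz\subset G_m$, the case $k=0$ being clear. Write $\equiv$ for congruence modulo $S_{m+2}$. By the inductive hypothesis,
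\[
\beta_jz_i\equiv-z_i\qquad\text{if }|i-j|\ge2 .
\]
If $|i-j|=1$, then $I_jz_i$ and $H_jz_i$ are obtained from $z$ by two forks, so they lie in $G_{m+2}$. Also $e_jz_i=z_j$. Since $\mu$ is a unit, \eqref{eq:jac} gives
\[
\beta_jz_i\equiv-v^{-4}z_i-v^4z_j\qquad\text{if }|i-j|=1 .
\]
Finally $\beta_iz_i=v^{12}z_i$. These three rules give, for $i=1,3$,
\[
0=(\beta_{i+1}\beta_{i+2}\beta_{i+1}-\beta_{i+2}\beta_{i+1}\beta_{i+2})z_i\equiv(1-v^{-4})(v^{-4}z_i+v^8z_{i+2}).
\]
Hence $z_1\equiv v^{24}z_5$. Modulo $S_{m+2}$, the generators $\beta_1,\beta_2$ act by $-1$ on $z_5$, and the others act by $-1$ on $z_1$. So $z_1\in S_{m+2}$ by Lemma~\ref{lem:S}(1).
\end{proof}

\subsection{Surgery on arcs}

Identify $B_n$ with the mapping class group of a disc with marked points $1,\dots,n$ on its horizontal diameter. An \emph{arc} is an embedded path that joins two marked points and contains no others.

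Given an arc $\gamma$, choose $g\in B_n$ taking it to the segment $[1,2]$, and put
\[
\fuse_\gamma=\fuse_1g,\qquad \ca_\gamma=\ca_1g .
\]
The stabilizer of $[1,2]$ is generated by $\beta_1$ and by braids in which the first two strands run parallel. So a different choice of $g$ multiplies these morphisms on the left by a braid and a unit. This does not affect whether $\fuse_\gamma D\in N_{n-1}$ or $\ca_\gamma D\in N_{n-2}$. We regard the outputs of $\fuse_\gamma$ as the marked points of the disc in which $\gamma$ has been collapsed to a point.

Let $x$ be a marked point not on $\gamma$. A \emph{spur} from $x$ is an embedded path $\delta$ from $x$ to an interior point of $\gamma$, which otherwise avoids $\gamma$ and the marked points. Collapsing $\gamma$ turns $\delta$ into an arc. Let $\sigma_\delta\in B_{n-1}$ be the half twist along that arc. The spur also determines three new arcs.
\begin{itemize}
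\item The arc $\gamma_0$ is obtained by pushing $\gamma$ along $\delta$ and across $x$.
\item The arcs $\gamma_1$ and $\gamma_2$ start at the two ends of $\gamma$, follow $\gamma$ until just before $\delta$, and then run alongside $\delta$ to $x$.
\end{itemize}

\begin{lemma}\label{lem:surgery}
Assume that $\fuse_1G_{n-1}\subset N_{n-2}$. Let $D\in F_n$, and suppose that $\fuse_{\gamma_j}D\in N_{n-1}$ and $\ca_{\gamma_j}D\in N_{n-2}$ for $j=0,1,2$. Then
\[
(\sigma_\delta+1)\fuse_\gamma D\in N_{n-1}\qquad\text{and}\qquad \ca_\gamma D\in N_{n-2}.
\]
\end{lemma}

\begin{proof}
A neighborhood of $\gamma\cup\delta$ is a disc with three marked points. After applying a braid to $D$ and to the arcs, we may assume that $x=2$, $\gamma_1=[1,2]$ and $\gamma_2=[2,3]$, and that $\gamma$ and $\gamma_0$ run from $1$ to $3$ on the two sides of $2$.

On the first three strands, $\fuse_\gamma$ and $\fuse_{\gamma_0}$ are now $A$ and $B$ in some order, and $\sigma_\delta=\beta_1$. Likewise $\ca_\gamma$ and $\ca_{\gamma_0}$ are $\ca_1\beta_2^{\pm1}$. Apply \eqref{eq:key} and \eqref{eq:keycap} to $D$. The right sides lie in $N_{n-1}$ and $N_{n-2}$ respectively, by the hypotheses and Lemma~\ref{lem:N}.
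\end{proof}

\subsection{Removing a bridge}

\begin{proposition}\label{prop:main}
For all $n\geq2$ and all $i$, we have $\fuse_iG_n\subset N_{n-1}$ and $\ca_iG_n\subset N_{n-2}$.
\end{proposition}

\begin{proof}
We induct on $n$. The cases $n=2,3$ follow from \eqref{eq:simple}. Let $n\ge4$, and fix a tensor product $D\in F_n$ of cups and copies of $\tau$. We must show that
\begin{equation}\label{eq:goal}
\fuse_\gamma D\in N_{n-1}\quad\text{and}\quad\ca_\gamma D\in N_{n-2}\qquad\text{for every arc }\gamma .
\end{equation}

Call $[i,i+1]$ a \emph{segment of $D$} if both of its ends belong to the same tensor factor. In that case $D=\cu_iD'$ with $D'\in G_{n-2}$, or $D=\fork_iD'$ with $D'\in G_{n-1}$. Give weight $2$ to the left segment of each $\tau$, and weight $1$ to all other segments. For a marked point $x$, let $s(x)$ be the segment of largest weight containing $x$.

We may take the interior of $\gamma$ transverse to the segments. Let $\ell(\gamma)$ be the number of intersection points in the interior of $\gamma$, counted with weights. We prove \eqref{eq:goal} by a second induction, on $\ell(\gamma)$.

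\smallskip
\emph{Case 1: for some $x$ not on $\gamma$, the segment $s(x)$ misses the interior of $\gamma$.} This includes the case $\ell(\gamma)=0$. Either $s(x)$ is disjoint from $\gamma$, or they share exactly one endpoint. Choose $g$ taking $\gamma$ to $[1,2]$ and $s(x)$ to $[j,j+1]$, with $j=3$ or $j=2$ accordingly. Then $gD=\cu_jD''$ with $D''\in G_{n-2}$, or $gD=\fork_jD''$ with $D''\in G_{n-1}$.

If $j=3$, then $\fuse_1$ and $\ca_1$ can be moved below the cup or fork. So \eqref{eq:goal} follows from the induction on $n$ and Lemma~\ref{lem:N}. If $j=2$, we use
\[
\fuse_1\cu_2=\fork_1,\quad \ca_1\cu_2=1,\quad \ca_1\fork_2=\fuse_1,\quad \fuse_1\fork_2=H_1 .
\]
Since $H_1\in R[\beta_1^{\pm1}]+R\cu_1\ca_1$, the same two facts give \eqref{eq:goal}.

\smallskip
\emph{Case 2: for every $x$ not on $\gamma$, the segment $s(x)$ meets the interior of $\gamma$.} Let $\delta_x$ be the part of $s(x)$ from $x$ to the first intersection point. This is a spur.

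The three arcs that it determines have smaller $\ell$. Indeed, $\gamma_1$ and $\gamma_2$ keep proper subsets of the intersection points. The arc $\gamma_0$ loses a point on $s(x)$. It gains a point only if $x$ is the middle point of a copy of $\tau$, and then it loses weight $2$ and gains weight $1$. So Lemma~\ref{lem:surgery} applies. It shows that $\ca_\gamma D\in N_{n-2}$, and that $z=\fuse_\gamma D$ satisfies
\[
(\sigma_{\delta_x}+1)z\in N_{n-1}\subset S_{n-1}\qquad\text{for every $x$ not on $\gamma$.}
\]

The spurs $\delta_x$ are disjoint away from $\gamma$. When $\gamma$ is collapsed, they form an embedded star whose vertices are all $n-1$ marked points. The half twists along the edges of such a star generate $B_{n-1}$. By Lemma~\ref{lem:S}(1), $z\in S_{n-1}$.

If $n$ is even, then $z\in G_{n-1}$ by Lemma~\ref{lem:S}(2). If $n=5$, then $z\in G_4$ by Lemma~\ref{lem:five}. If $n\ge7$ is odd, write $z=\fuse_1gD$. By \eqref{eq:I},
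\[
\fork_1z=I_1gD=p(\beta_1)gD+\kappa\cu_1\ca_\gamma D .
\]
This lies in $G_n$, because $\ca_\gamma D\in N_{n-2}=G_{n-2}$. Thus $z\in N_{n-1}$ in all cases.
\end{proof}

\begin{corollary}\label{cor:FG}
If $n$ is odd, or if $v^{12}+1$ is invertible, then $F_n=G_n$.
\end{corollary}

\begin{proof}
Put a diagram in bridge position, by pulling its vertices and minima to the bottom and its maxima to the top. Up to a unit coming from the framing, it is then an element of $G_{n+2k}$ followed by $k$ caps. Under either hypothesis $N_{n+2j}=G_{n+2j}$ for all $j\geq0$. So Proposition~\ref{prop:main} removes the caps one at a time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:suff}]
Corollary~\ref{cor:FG} gives the statements about $F_1$ and $F_3$, and also $F_5=G_5$. For the even spaces we induct on the number of crossings. By \eqref{eq:cross}, a crossing can be changed modulo diagrams with fewer crossings.

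A closed diagram with a vertex is $\ca\fuse_1$ applied to an element of $F_3=R\tau$, so it is a multiple of the empty diagram. A closed diagram without vertices becomes an unlink after crossing changes. This proves the statement about $F_0$.

Now take a diagram in $F_n$ with $n=2$ or $4$. Suppose that some boundary point lies on a component with a vertex. Pulling the nearest vertex up to the boundary writes the diagram as an element of $\fuse_iF_{n+1}=\fuse_iG_{n+1}$. By Proposition~\ref{prop:main} this lies in $N_n=G_n$. Otherwise, crossing changes split off the closed components and make the remaining strands unknotted and layered. The closed part is a scalar, and the rest lies in $G_n$. Lemma~\ref{lem:four} completes the proof.
\end{proof}

\section{Finite generation}

The category $\QExc_{R,v,w}$ is obtained by base change from a localization of $\mathbb Q[v,w]$. So in this section we may assume that $R$ is Noetherian. We call an $R$-module \emph{finite} if it is finitely generated.

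\subsection{A cubic quotient of the braid algebra}

Put $h_i=\beta_i-\beta_i^{-1}$. Let $Q_n$ be the quotient of $R[B_n]$ by the relations $p(\beta_i)=0$ and
\begin{equation}\label{eq:ishii}
(\beta_ih_{i+1}\beta_i^{-1}-\beta_i^{-1}h_{i+1})(\beta_i+1)=h_{i+1}h_i .
\end{equation}
This is Marin's algebra \cite{Mar2}, with eigenvalues $-1,w^2,v^2w^{-2}$. Relation \eqref{eq:ishii} can also be written
\[
\beta_ih_{i+1}\beta_i^{-1}-\beta_i^{-1}h_{i+1}\beta_i=h_{i+1}h_i-h_ih_{i+1},
\]
so reversal of braid words is an anti-automorphism of $Q_n$.

Let $J_n\subset\End(n)$ be the span of the morphisms $g\fork_1\varphi$ and $g\cu_1\psi$, where $g\in B_n$ and $\varphi,\psi$ are arbitrary. It is stable under multiplication by braids on both sides.

\begin{lemma}\label{lem:J}
The kernel of $R[B_n]\to Q_n$ maps into $J_n$.
\end{lemma}

\begin{proof}
By \eqref{eq:I}, $p(\beta_i)\in J_n$. Rotating \eqref{eq:key} through $180^\circ$ gives
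\[
c(\beta_1\fork_2\beta^{-1}-\beta_1^{-1}\fork_2)(\beta+1)=(\fork_2-\fork_1)f(\beta)+\mu(\cu_1-\cu_2)\fuse .
\]
Add a strand on the right and apply $\fuse_3$. The terms containing $\fork_1$ or a cup land in $J_3$, and $\fuse_3\fork_2=H_2$. Thus
\[
c(\beta_1H_2\beta_1^{-1}-\beta_1^{-1}H_2)(\beta_1+1)\equiv H_2f(\beta_1)\pmod{J_3}.
\]
Now $H_2\equiv ch_2+\mu$ and $f(\beta_1)\equiv ch_1$. The terms containing $\mu$ contribute $c\mu h_1$ to each side. What remains is $c^2$ times \eqref{eq:ishii}.
\end{proof}

We use two published facts. First, for $n\le5$ the quotient of $R[B_n]$ by a cubic relation on the generators, with invertible leading and constant coefficients, is finite \cite{Mar1}. Second, the commutator subgroup of $B_m$ is perfect for $m\ge5$ \cite{GL}.

\begin{proposition}\label{prop:Q}
The algebra $Q_n$ is finite for every $n$.
\end{proposition}

\begin{proof}
By the first fact and induction, we may assume that $n\ge6$ and that $Q_{n-1}$ is finite. Let $\mathfrak k$ be the augmentation ideal of the commutator subgroup of $B_{n-1}$, and put $\fc=\mathfrak k R[B_{n-1}]$. This is the two-sided ideal of $R[B_{n-1}]$ generated by the $\beta_i-\beta_{i+1}$. By the second fact $\mathfrak k^2=\mathfrak k$. Since $\mathfrak k\subset\fa$, we get
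\begin{equation}\label{eq:perfect}
\fa\fc=\fc\qquad\text{in }R[B_{n-1}].
\end{equation}

It is enough to show that $Q_n\fc$ is finite. For then $\fc Q_n$ is finite, by reversal of words. Writing $Q_n\fc=\sum_jRq_jc_j$ with $q_j\in Q_n$ and $c_j\in\fc$, we see that $Q_n\fc Q_n=\sum_jq_j\fc Q_n$ is finite. Modulo this ideal all the $\beta_i$ coincide, so the quotient is finite too.

Let $*$ be the right end of the horizontal diameter. A \emph{tether} is an embedded path from $*$ to a marked point that avoids the other marked points. The group $B_n$ acts transitively on isotopy classes of tethers, and $B_{n-1}$ is the stabilizer of the straight tether $\alpha_0$ ending at $n$. For $\alpha=g\alpha_0$, let $V(\alpha)$ be the image of $g\fc$ in $Q_n$. It is finite, it depends only on $\alpha$, and $Q_n\fc=\sum_\alpha V(\alpha)$.

Let $r_x$ be the vertical ray from the marked point $x$ down to the boundary. The tethers that miss $r_x$ form one orbit of a conjugate of $B_{n-1}$, and that subgroup spans a finite submodule of $Q_n$. So the sum $V_0$ of the $V(\alpha)$, over all tethers that miss some ray, is finite.

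We show that $V(\alpha)\subset V_0$ for every $\alpha$, by induction on the number of intersections of the interior of $\alpha$ with the rays. We may assume that $\alpha$ meets every ray. For each marked point $x$ not on $\alpha$, let $\delta_x$ be the part of $r_x$ from $x$ to its first intersection with $\alpha$. Cutting along $\alpha$ leaves a disc whose $n-1$ marked points are joined to the boundary by the disjoint paths $\delta_x$. So the stabilizer of $\alpha$ is generated by half twists $\sigma$, each of which exchanges two points $x,x'$ inside a neighborhood of $\alpha\cup\delta_x\cup\delta_{x'}$. By \eqref{eq:perfect},
\[
V(\alpha)=\sum_\sigma(\sigma+1)V(\alpha).
\]

Fix one $\sigma$, and suppose that $\delta_x$ lands farther from $*$ along $\alpha$ than $\delta_{x'}$ does. The neighborhood is a disc with three marked points. Put $s_1=\beta_{n-2}$ and $s_2=\beta_{n-1}$. We can choose $k\in B_n$ carrying a neighborhood of $\alpha_0\cup[n-2,n]$ to this disc, in such a way that:
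\begin{itemize}
\item the four tethers $ks_1^{\pm1}s_2^{\pm1}\alpha_0$ are $\alpha$ and the results of pushing $\alpha$ along $\delta_x$ across $x$, along $\delta_{x'}$ across $x'$, or both;
\item the two tethers $ks_2^{\pm1}\alpha_0$ follow $\alpha$, possibly pushed across $x'$, and then run alongside $\delta_x$ to $x$.
\end{itemize}
Apart from $\alpha$ itself, all of these have fewer intersections with the rays.

Let $g$ be the one among the $ks_1^{\pm1}s_2^{\pm1}$ with $g\alpha_0=\alpha$. Then $\sigma=gs_1g^{-1}$, so $(\sigma+1)V(\alpha)=g(s_1+1)\fc$. Multiply \eqref{eq:ishii} for $i=n-2$ by $k$ on the left and by elements of $\fc$ on the right. This shows that $g(s_1+1)\fc$ lies in the sum of the modules $V$ of the other five tethers. By induction it lies in $V_0$.
\end{proof}

\subsection{The box spaces}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
By Corollary~\ref{cor:FG}, $F_n=R[B_n]T$, where $T$ is the finite set of tensor products of cups and copies of $\tau$ with $n$ boundary points. We prove finiteness by induction on $n$.

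By Proposition~\ref{prop:Q} there is a finite set $W\subset B_n$, containing $1$, that spans $Q_n$. For $g\in W$ and each $\beta_i^{\pm1}$, write $g\beta_i^{\pm1}$ as an element of $RW$ plus an element $j$ of the kernel of $R[B_n]\to Q_n$. This gives finitely many elements $j$. Induction on word length shows that $R[B_n]=RW+\sum_jjR[B_n]$. Hence
\[
F_n=RWT+\sum_jjF_n .
\]
By Lemma~\ref{lem:J}, each $jF_n$ lies in a finite sum of modules of the form $g\fork_1F_{n-1}$ and $g\cu_1F_{n-2}$. These are finite by induction.
\end{proof}

\section{Special values}

\subsection{Trivalent ribbon categories}

\begin{proof}[Proof of Theorem~\ref{thm:rec}]
The functor \eqref{eq:functor} is full, and by Theorem~\ref{thm:suff} it is bijective on the $0$-box space. So a morphism is negligible if and only if its image is. This proves the first statement. Finite dimensionality follows from Theorem~\ref{thm:fg}, since $v^8\ne1$.

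For the converse, the empty diagram is non-zero. The strand and $\tau$ pair with themselves to give $d$ and $bd$, so they are non-zero too. Now apply Theorem~\ref{thm:suff}.
\end{proof}

\subsection{Intersections of known families}

To each group $G$ in the exceptional, $F4$ and $G2$ families, with its distinguished representation, \cite[\S\S6.6--6.7]{MST} attaches a curve $q\mapsto(v(q),w(q))$. For $q$ in a dense set there is a ribbon functor from $\QExc_{\CC,v(q),w(q)}$ to representations of the quantum group. The resulting Reshetikhin--Turaev invariants of closed graphs are rational functions of a root of $q$. At a value of $q$ where all of them are regular, the \emph{semisimplified diagram category} is the category of trivalent tangles modulo the morphisms that are negligible for this evaluation.

\begin{corollary}\label{cor:int}
Suppose that two of these curves pass through a point $(v,w)$ at which no element of $\bfP$ vanishes. Then the two invariants of any framed trivalent graph are regular there and are equal. The two semisimplified diagram categories are therefore isomorphic. In particular, the equivalences of such categories conjectured in \cite[\S6.8]{MST} hold.
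\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:suff} over $R=\mathbb Q[v,w][\bfP^{-1}]$. A closed graph $\Gamma$ equals $P_\Gamma$ times the empty diagram, for some $P_\Gamma\in R$. By density, its invariant along either curve is $P_\Gamma(v(q),w(q))$.
\end{proof}

\subsection{Modular categories}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
Call the functors $\Phi_i$. When we argue about one $\cC_i$ at a time, we may apply a field automorphism and assume that it is unitary.

The image of $\Phi_i$ is closed under adjoints, since the crossing is unitary, and since the spaces containing the cup and the fork are one dimensional. So the image has semisimple endomorphism algebras and no non-zero negligible morphisms. By Theorem~\ref{thm:suff}, the kernel of $\Phi_i$ is exactly the negligible ideal. Let $\cE$ be the additive and idempotent completion of the quotient by this ideal. It is semisimple and independent of $i$, and we have faithful ribbon functors $\Phi_i\colon\cE\to\cC_i$.

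Let $\cT\subset\cE$ consist of the objects whose double braiding with the strand is trivial. It is a symmetric tensor subcategory. Since $X_i$ generates the modular category $\cC_i$, the functor $\Phi_i$ sends objects of $\cT$ to sums of copies of $\mathbf 1$.

Conversely, let $Z\in\cE$ be simple with $\Hom(\mathbf 1,\Phi_iZ)\ne0$. A loop of the strand around $Z$ acts by a scalar, and restricting to the trivial summand shows that the scalar is $d$. So the double braiding on $\Phi_iZ\otimes X_i$ is a unitary with the same trace as the identity. It is therefore the identity, and $Z\in\cT$.

For $M\in\cE$, let $M^{\cT}$ be its largest summand in $\cT$. We have shown that
\[
\Hom(\mathbf 1,\Phi_iM)=\omega_i(M^{\cT}),
\]
where $\omega_i=\Hom(\mathbf 1,\Phi_i(-))$ is a symmetric fiber functor on $\cT$. The tensor isomorphisms $\omega_1\to\omega_2$ form a non-empty affine scheme \cite[Theorem 3.2]{DM}. Its coordinate ring has countable dimension, so it has a $\CC$-point.

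We obtain isomorphisms $\Hom(\mathbf 1,\Phi_1M)\cong\Hom(\mathbf 1,\Phi_2M)$ that are natural in $M$ and compatible with tensor products. By duality they give isomorphisms
\[
\Hom(\Phi_1M,\Phi_1M')\cong\Hom(\Phi_2M,\Phi_2M').
\]
These respect composition, because composition is a tensor product followed by an evaluation map from $\cE$. They also match the morphisms coming from $\cE$, including braidings and twists. Taking idempotent completions gives the equivalence.
\end{proof}

For a primitive $52$nd root of unity $q$, let $\cC(q)$ be the semisimplified category of tilting modules for $U_q(\mathfrak f_4)$, with short roots of squared length $2$. These categories are the Galois conjugates of $F_4$ at level $4$, which is modular \cite{BK} and unitary \cite{Wen}. By Sawin's classification of closed subsets of the Weyl alcove \cite[Theorem 1]{Saw}, each of their non-trivial simple objects is a tensor generator.

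\begin{corollary}\label{cor:F4}
There is a ribbon equivalence $\cC(q)\simeq\cC(q^{31})$ sending the $26$-dimensional representation to the $52$-dimensional one. Moreover, $\cC(q)$ is equivalent to its reverse $\cC(q)^{\mathrm{rev}}$.
\end{corollary}

\begin{proof}
At level $4$ the classical decompositions
\[
26^{\otimes2}=1+26+273+52+324,\qquad 52^{\otimes2}=1+52+1274+324+1053
\]
still hold. The crossing $\beta$ acts on a summand $Z$ of $X\otimes X$ by $\pm q^{C_X-C_Z/2}$, with the minus sign on the exterior square. The Casimir values $C$ of $26,52,273,324,1274,1053$ are $24,36,48,52,72,80$. So the eigenvalues are as follows.
\[
\begin{array}{c|c|c}
X&\text{on }X&\text{on the last three summands}\\ \hline
26&q^{12}&-1,\ -q^6,\ q^{-2}\\
52&-q^{18}&-1,\ q^{10},\ q^{-4}
\end{array}
\]

In each row, the vertex generates a trivalent ribbon category whose $4$-box space has dimension at most $5$. The middle column is $-v^6$, so $v^{10}\neq1$ and $v^{12}\ne1$. We therefore have a functor \eqref{eq:functor}. By \eqref{eq:I}, the three distinct numbers in the last column are $-1,w^2,v^2w^{-2}$. They determine $(v,w)$ up to the substitutions $v\mapsto-v$, $w\mapsto-w$ and $w\mapsto v/w$, and these do not change $\QExc_{\CC,v,w}$ up to ribbon isomorphism \cite[\S1.6]{MST}.

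The last column of the first row at $q$ agrees, as a set, with that of the second row at $q^{31}$. So Theorem~\ref{thm:mod} gives $\cC(q)\simeq\cC(q^{31})$. Since $31^2\equiv25\pmod{52}$, applying this twice gives $\cC(q)\simeq\cC(-q^{-1})$. Finally, the object $26$ has the same eigenvalues in $\cC(-q^{-1})$ as in $\cC(q)^{\mathrm{rev}}$, so Theorem~\ref{thm:mod} applies once more.
\end{proof}

\end{document}
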